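\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Sn}{{\mathfrak S}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[Recognizing pattern-avoiding permutations]
{Recognizing pattern-avoiding permutations:\\ the exponent is $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to logarithmic factors in the exponent, the cost of deciding whether a permutation of length $n$ avoids a pattern of length $k$. The problem can be solved in time $2^{k^{3/2}(\log k)^{O(1)}}n$. Under the Exponential Time Hypothesis, it cannot be solved in time $2^{o(k^{3/2}/\log k)}n^{O(1)}$.

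The lower bound rests on a combinatorial fact: tuples of $s$-bit integers, of bounded length, can always be listed so that no coordinate displays a grid of side larger than $O(s)$. The upper bound rests on an estimate of the F\"uredi--Hajnal limit that is valid for every pattern.

The listing theorem also shows that every permutation of length $n$ is the product of two permutations avoiding one explicit pattern of length $O(\log^2 n)$.
\end{abstract}

\maketitle

\section{Introduction}

We identify a permutation, and more generally a word $w_1\cdots w_n$ over the integers, with the set of points $(i,w_i)$. A permutation $\tau\in\Sn_n$ \emph{contains} $\pi\in\Sn_k$ if some $k$ points of $\tau$ are ordered like those of $\pi$, both horizontally and vertically. Otherwise $\tau$ \emph{avoids} $\pi$. We call $\pi$ the \emph{pattern} and $\tau$ the \emph{text}.

When $\pi=12\cdots k$, avoidance is governed by a short list of numbers. Read the points of $\tau$ from bottom to top, and record, for each $j<k$, the leftmost position at which an increasing subsequence of length $j$ ends. Updating these records detects $\pi$ in time $O(kn)$~\cite{schensted}. The same records label the generating tree from which Bousquet-M\'elou~\cite{mbm} derives Gessel's enumeration~\cite{gessel} of permutations with no long increasing subsequence.

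For a general pattern, merely recognizing the permutations that one would like to count is difficult: Bose, Buss and Lubiw proved that containment is NP-complete~\cite{bbl}. Nevertheless, each fixed pattern can be detected in linear time.

\begin{Theorem}[\cite{gm,fox}]\label{thm:gm}
One can decide whether $\tau\in\Sn_n$ contains $\pi\in\Sn_k$ in time $2^{O(k^2)}n$.
\end{Theorem}

Guillemot and Marx~\cite{gm} obtained the bound $2^{O(k^2\log k)}n$, through a decomposition of the text that later grew into the theory of twin-width~\cite{tww}. Fox~\cite{fox} removed the logarithm. Other algorithms run in time $n^{k/4+o(k)}$, and \emph{counting} occurrences is known to be hard with respect to the parameter $k$~\cite{bkm}. For the decision problem, we know of no earlier lower bound that excludes the time $2^{O(k\log k)}n^{O(1)}$. A reduction in which $n$ is polynomial in $k$ cannot exclude it, since exhaustive search then achieves this time.

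What is the true dependence on $k$? Our main result is that the correct exponent is neither $1$ nor $2$. Recall that the \emph{Exponential Time Hypothesis} (ETH) implies that 3-SAT formulas with $N$ clauses cannot be decided in time $2^{o(N)}$~\cite{ipz}.

\begin{Theorem}\label{thm:main}
Consider the problem of deciding whether $\tau\in\Sn_n$ contains $\pi\in\Sn_k$.
\begin{enumerate}
\item[(i)] It can be solved in time $2^{k^{3/2}(\log k)^{O(1)}}\,n$.
\item[(ii)] Under ETH, it cannot be solved in time $2^{o(k^{3/2}/\log k)}\,n^{O(1)}$. This remains true if $n^{O(1)}$ is replaced by $n^{o(k/\log k)}$.
\end{enumerate}
\end{Theorem}

Each half comes from an unconditional combinatorial theorem. For the first, let $\ex(N,\pi)$ be the largest number of ones in an $N\times N$ binary matrix whose ones avoid $\pi$. Marcus and Tardos~\cite{mt} proved that this function is at most linear. Since it is superadditive, the \emph{F\"uredi--Hajnal limit}
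$$
c(\pi)=\lim_{N\to\infty}\frac{\ex(N,\pi)}N=\sup_N\frac{\ex(N,\pi)}N
$$
exists. Theorem~\ref{thm:gm} relies on Fox's bound $c(\pi)=2^{O(k)}$. For \emph{almost all} patterns, the exponent was lowered to $k^{2/3+o(1)}$ by Cibulka and Kyn\v cl~\cite{ck}, and recently to $O(\sqrt k\log^{5/2}k)$ by Geneson~\cite{geneson}. We need a bound that allows no exception.

\begin{Theorem}\label{thm:fh}
There is an absolute constant $C$ such that $\log c(\pi)\le C\sqrt k\,(\log k)^{C}$ for every $k\ge2$ and every $\pi\in\Sn_k$.
\end{Theorem}

For the second half, say that a set of points contains an \emph{$\ell$-grid} if one can choose $\ell$ disjoint intervals on each axis so that each of the $\ell^2$ resulting rectangles holds a point. An example is the permutation $\gamma_\ell$ of length $\ell^2$ given by
\begin{equation}\label{eq:gamma}
\gamma_\ell(i\ell+j+1)=j\ell+\ell-i,\qquad 0\le i,j<\ell .
\end{equation}
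If the pairs of $s$-bit integers are listed lexicographically, their first coordinates form a monotone word, but their second coordinates contain a $2^s$-grid. One can do exponentially better.

\begin{Theorem}\label{thm:list}
Let $p,s\ge1$ and $\ell=16p(s+1)$. The tuples of $\{0,\ldots,2^s-1\}^p$ can be listed in such a way that none of the $p$ coordinate words contains an $\ell$-grid. Such a list can be computed deterministically in time $2^{O(ps)}$.
\end{Theorem}

Theorem~\ref{thm:list} lets us write arbitrary constraints on $s$-bit unknowns in a text that avoids a pattern of length $O(s^2)$. A single copy of that pattern, planted in the text, then pins down every occurrence of a larger one. In this way a pattern of length $k$ can guess about $k$ unknowns of about $\sqrt k$ bits each, which accounts for the exponent $3/2$.

The listing theorem has a consequence of independent interest.

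\begin{Corollary}\label{cor:prod}
Let $n\ge2$ and $\ell=32(\lceil\log n\rceil+1)$. Every permutation of $\Sn_n$ is the product of two permutations that avoid $\gamma_\ell$.
\end{Corollary}

Several ideas below are borrowed. The algorithm is a variant of that of Guillemot and Marx. The random structure behind Theorem~\ref{thm:list} is Fox's system of dyadic rectangles~\cite{fox}, which he used to build one dense matrix with no large grid. Fox observed that his matrix limits the method of~\cite{gm}; Theorem~\ref{thm:main} turns this into a limit on all algorithms. Selecting strips by pairs of points, around an anchor, comes from the hardness proofs for constrained versions of pattern matching~\cite{gm,bkm}. Finally, the last step in the proof of Theorem~\ref{thm:fh} is a theorem of Cibulka and Kyn\v cl.

\medskip
The paper is organized as follows. Section~\ref{sec:algo} describes the algorithm, and reduces Theorem~\ref{thm:main}(i) to Theorem~\ref{thm:fh}. Section~\ref{sec:tools} presents two probabilistic ingredients: the listing theorem and a rounding lemma. We prove the lower bound in Section~\ref{sec:lower}, and Theorem~\ref{thm:fh}, which takes more computation, in Section~\ref{sec:upper}.

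\medskip
We close this introduction with some conventions. The symbol $\log$ denotes the binary logarithm. Running times refer to the word RAM. A \emph{line} of a matrix is a row or a column. To \emph{merge} consecutive lines is to replace them by their entrywise maximum. A \emph{minor} of a binary matrix $M$ is obtained by deleting and merging lines. If a minor of $M$ contains a permutation, then so does $M$.

\section{Divisions and dynamic programming}\label{sec:algo}

In this section $k\ge2$, and we are given a positive integer $c\ge c(\pi)$.

\subsection{Coarsening the text}
A \emph{division} of $\tau$ cuts its positions into intervals, and its values into intervals. This defines vertical and horizontal \emph{bands}, which intersect in \emph{cells}. A cell is \emph{occupied} if it holds a point of $\tau$. The \emph{degree} of a band is its number of occupied cells.

\begin{Lemma}\label{lem:div}
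In time $(2c)^{O(1)}n$, one can either conclude that $\tau$ contains $\pi$, or construct divisions $\Delta_0,\ldots,\Delta_J$ with the following properties:
\begin{itemize}
\item[--] $\Delta_0$ is the finest division, and $\Delta_J$ has a single cell;
\item[--] each cell of $\Delta_{j+1}$ is the union of at most two cells of $\Delta_j$;
\item[--] all degrees are at most $6c$, and the divisions have at most $24n$ bands altogether.
\end{itemize}
\end{Lemma}

\begin{proof}
Suppose that $\Delta_j$ has $a\ge2$ bands in one direction and $b\le a$ in the other. Its occupied cells form a minor of the matrix of $\tau$. If there are more than $ca$ of them, then $\tau$ contains $\pi$.

Otherwise, form $\lfloor a/2\rfloor\ge a/3$ disjoint pairs of adjacent bands in the first direction. Fewer than $a/6$ pairs have total degree above $6c$. Merge each of the other pairs. Degrees in the second direction do not increase, and the number of bands drops by at least $a/6\ge(a+b)/12$. Hence $\Delta_j$ has at most $2n(11/12)^j$ bands. Keeping for each band the list of its occupied cells gives the stated time.
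\end{proof}

\subsection{Placing the pattern}

\begin{Proposition}\label{prop:algo}
One can decide whether $\tau$ contains $\pi$ in time $(ck)^{O(k)}n$.
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lem:div}. A \emph{placement} in $\Delta_j$ maps a non-empty set $S$ of points of $\pi$ to occupied cells. It is \emph{realizable} if $\tau$ has an occurrence of $S$ in which each point lies in its prescribed cell. Join two points of $S$ when their cells share a band. The relative position of two points from different connected components is determined by their cells. Consequently, a placement is realizable if and only if it weakly preserves the horizontal and vertical orders and each of its components is realizable.

A connected placement can be grown from the leftmost point of $S$. At each step one chooses a new point, an old point, and one of at most $12c$ cells sharing a band with the cell of the old point. So at most $(13ck^2)^k$ connected placements have their leftmost point in a given cell.

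For $j=0,\ldots,J$, we store in each occupied cell of $\Delta_j$ the list of those that are realizable. For $j=0$, these are the placements with $|S|=1$. A placement in $\Delta_{j+1}$ is realizable exactly when one of its at most $2^k$ refinements to $\Delta_j$ is, and we test this by looking up the components in the stored lists. The work is $(ck)^{O(k)}$ per occupied cell, and there are $O(cn)$ such cells in all. Finally, $\tau$ contains $\pi$ if and only if the placement of all of $\pi$ in the single cell of $\Delta_J$ is realizable.
\end{proof}

Thus Theorem~\ref{thm:main}(i) follows from Theorem~\ref{thm:fh}.

\section{Two ingredients}\label{sec:tools}

\subsection{Listing tuples with no large grid}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Put $h=p(s+1)$, so that $\ell=16h$. Let $\mathcal Y$ be the binary tree of dyadic intervals of $\{0,\ldots,2^s-1\}$. Each integer belongs to $s+1$ of these intervals. Let $\mathcal X$ be a complete binary tree of depth $\ell$. We shall put each tuple on a leaf of $\mathcal X$, and read the leaves from left to right, breaking ties arbitrarily.

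Choose $r$ with $h<2^r\le2h$. Consider the triples $(i,x,J)$, where $1\le i\le p$, the node $x\in\mathcal X$ has depth at least $r$, and $J\in\mathcal Y$. Declare each triple \emph{forbidden} with probability $1/(4h)$, independently. A node $x$ is \emph{blocked} for the tuple $t$ if some triple $(i,x,J)$ with $t_i\in J$ is forbidden. By a \emph{subtree} we mean a set of nodes closed under taking ancestors. We want two properties:
\begin{enumerate}
\item[(A)] for every tuple, some path from the root of $\mathcal X$ to a leaf has no blocked node;
\item[(B)] for every $i$ and all subtrees $X\subset\mathcal X$ and $Y\subset\mathcal Y$ with $\ell$ nodes each, the set $\{i\}\times X\times Y$ contains a forbidden triple.
\end{enumerate}

Fix a tuple. Nodes are blocked independently, each with probability at most $1/4$. Call a node \emph{dead} if every path from it down to a leaf contains a blocked node. By induction from the leaves, a node is dead with probability at most $1/4+(1/2)^2=1/2$. The tuple violates (A) only if all $2^r$ nodes of depth $r$ are dead. So the expected number of violations of (A) is at most $2^{ps}2^{-h-1}\le1/4$.

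A binary tree has at most $4^\ell$ subtrees with $\ell$ nodes. Fewer than $2h$ nodes of $X$ have depth less than $r$, so $\{i\}\times X\times Y$ contains at least $14h\ell$ triples that may be forbidden. The expected number of violations of (B) is therefore at most
$$
p\,16^\ell\Big(1-\frac1{4h}\Big)^{14h\ell}\le p\,\big(16e^{-7/2}\big)^\ell\le p\,2^{-\ell}\le\frac14 .
$$
Hence some choice satisfies (A) and (B).

To find one, decide the triples one at a time, never increasing the conditional expectation of the total number of violations. There are $2^{O(ps)}$ triples and $2^{O(ps)}$ possible violations. The conditional probability of a violation is given by a recursion along $\mathcal X$ in case (A), and by a product in case (B). It is a rational number with $2^{O(ps)}$ digits. So the whole computation takes time $2^{O(ps)}$.

Now put each tuple on a leaf provided by (A). Suppose that the $i$th coordinate word has an $\ell$-grid, with position intervals $I_1,\ldots,I_\ell$ and value intervals $J_1,\ldots,J_\ell$.

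Let $Y$ be the subtree of dyadic intervals that contain some $J_j$. The smallest dyadic interval containing $J_j$ is either a singleton, or has its two middle elements in $J_j$. These $\ell$ intervals are thus distinct, and $|Y|\ge\ell$.

Let $X$ be the subtree of nodes that lie above all the tuples of some $I_j$ (a leaf lies above its own tuples). If the tuples of some $I_j$ sit on a single leaf, then $|X|>\ell$. Otherwise, the lowest node above $I_j$ has tuples of $I_j$ under both of its children. Two disjoint intervals of the list cannot have this property for the same node, so again $|X|\ge\ell$.

For $x\in X$ and $J\in Y$, the grid provides a tuple $t$ under $x$ with $t_i\in J$. As $x$ is not blocked for $t$, the triple $(i,x,J)$ is not forbidden. Pruning $X$ and $Y$ to $\ell$ nodes contradicts (B).
\end{proof}

Deleting letters creates no grid, so the theorem applies to any subset of the tuples.

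\begin{proof}[Proof of Corollary~\ref{cor:prod}]
Given $\sigma\in\Sn_n$, list the pairs $(i-1,\sigma(i)-1)$ as in Theorem~\ref{thm:list}. After adding $1$, the coordinate words are permutations $\alpha$ and $\beta=\sigma\alpha$ with no $\ell$-grid. The inverse of $\alpha$ has none either. Hence both factors of $\sigma=\beta\alpha^{-1}$ avoid $\gamma_\ell$.
\end{proof}

\subsection{From expected sums to actual sums}

The next lemma will be used three times in Section~\ref{sec:upper}. Its proof is the rounding argument of Beck and Fiala~\cite{bf} and Karp et al.~\cite{karp}, applied to each side in turn.

\begin{Lemma}\label{lem:round}
Let $U$ and $V$ be disjoint finite sets, and let $(\xi_x)_{x\in U\cup V}$ be independent random variables with finite ranges. For $u\in U$ and $v\in V$, let $y_{uv}\ge0$ be a function of $\xi_u$ and $\xi_v$. Assume that every row sum and every column sum of the array $(y_{uv})$ has expectation at most $\la$, where $\la>0$. Then, for some outcome, all these sums are at most $16\la$.
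\end{Lemma}

\begin{proof}
We show how to fix the $\xi_u$, for $u\in U$, so that all expected sums are at most $4\la$. Repeating the operation for $V$ then proves the lemma.

For a value $\alpha$ of $\xi_u$, let $x_{u\alpha}(v)=\E\,y_{uv}(\alpha,\xi_v)$. Keep only the values for which $\sum_vx_{u\alpha}(v)\le2\la$. By Markov's inequality they have total probability at least $1/2$. Let $p_{u\alpha}$ be their conditional probabilities. Then $\sum_\alpha p_{u\alpha}=1$ for each $u$, and
$$
S_v:=\sum_{u,\alpha}p_{u\alpha}\,x_{u\alpha}(v)\le2\la\qquad\hbox{for each }v.
$$
We now move the $p_{u\alpha}$ to $0$ or $1$. Let $F$ be the set of pairs with $0<p_{u\alpha}<1$. Suppose that it is non-empty and involves $f$ distinct indices $u$. Then $\sum_F(1-p_{u\alpha})=|F|-f>0$. Call $v$ \emph{tight} if
$$
\sum_{(u,\alpha)\in F}(1-p_{u\alpha})\,x_{u\alpha}(v)>2\la .
$$
These quantities add up, over all $v$, to at most $2\la(|F|-f)$. So fewer than $|F|-f$ indices are tight. We can therefore move the coordinates of $F$ in a non-zero direction that preserves the sums $\sum_\alpha p_{u\alpha}$ and the tight $S_v$. We do so until a further coordinate reaches $0$ or $1$, and start again.

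In the end one value is selected for each $u$. A sum $S_v$ does not change until the first time $v$ is not tight. From then on, it can gain at most $2\la$ in total, by the definition of tightness. Thus $S_v\le4\la$, as required.
\end{proof}

\section{Hard texts with no large grid}\label{sec:lower}

We now prove Theorem~\ref{thm:main}(ii).

\subsection{Systems of constraints}
An \emph{$(m,s)$-system} consists of a set $V$ of \emph{unknowns}, with values in $\Sigma=\{0,\ldots,2^s-1\}$, and a set $U$ of \emph{constraints}, with $|U|+|V|=m$. A constraint $u$ has a non-empty \emph{scope} $V_u\subset V$ of size at most $3$, and a set $R_u\subset\Sigma^{V_u}$ of allowed tuples. Each unknown belongs to at most $4$ scopes. A \emph{solution} is an assignment of the unknowns whose restriction to each $V_u$ lies in $R_u$.

The following lemma is a form of Marx's lower bound~\cite{marx}, obtained by routing as in~\cite{cdnw}. We give the proof because the relation between $m$ and $s$ matters here.

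\begin{Lemma}\label{lem:sat}
From a 3-SAT formula with $N$ clauses one can construct, in time $2^{O(s)}$, an $(m,s)$-system with $s=\Theta((N\log N)^{1/3})$ and $m=O(s^2)$, which has a solution if and only if the formula is satisfiable.
\end{Lemma}

\begin{proof}
We may assume that $N$ is large. Introduce one bit for each occurrence of a variable, and add dummy bits to reach a power of two, $2^\nu=\Theta(N)$. List the bits in two ways: grouped by clause, and grouped by variable. The formula is satisfiable if and only if the bits can be chosen so that:
\begin{enumerate}
\item[(a)] in the first list, each group satisfies its clause;
\item[(b)] in the second list, adjacent bits of the same variable are equal.
\end{enumerate}

Write the positions in a list with $\nu$ binary digits. By the theorem of Bene\v s~\cite{benes}, the permutation taking the first list to the second is a product of $2\nu-1$ permutations, computable in polynomial time, each of which can alter only one specified digit of the positions. This gives a sequence of $2\nu$ lists.

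Let $s$ be the least power of two with $s^3\ge N\log N$. Cut each list into words of $s$ bits, and take these words as unknowns. Each word of a list after the first is a function of at most two words of the previous list, and each word is used at most twice in this way. We make one constraint for each of these functions. Conditions (a) and (b) are expressed by one constraint for each pair of adjacent words in the first and last lists. This system has the required form, and $m=O(\nu2^\nu/s)=O(s^2)$.
\end{proof}

\subsection{The text and the pattern}
Fix an $(m,s)$-system. We may assume that no $R_u$ is empty. Order $U$ and $V$ arbitrarily. Put $\ell=48(s+1)$, and order each $R_u$ by Theorem~\ref{thm:list}, so that none of its coordinate words has an $\ell$-grid.

To the right of the origin, draw disjoint closed vertical \emph{strips} $(u,t)$, for $u\in U$ and $t\in R_u$. They are arranged from left to right according to $u$, then to $t$. Above the origin, draw disjoint closed horizontal strips $(v,a)$, for $v\in V$ and $a\in\Sigma$. They are arranged from bottom to top according to $v$, then to $a$. Let $T$ consist of the following points, chosen with distinct abscissas and distinct ordinates.
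\begin{itemize}
\item[--] The origin.
\item[--] The \emph{links}, in the north-east quadrant. For $u\in U$, $t\in R_u$ and $v\in V_u$, there is one link interior to both strips $(u,t)$ and $(v,t_v)$. The links of any one strip form an increasing sequence.
\item[--] The \emph{markers} of the vertical strips, in the south-east quadrant. Each strip has two, one on each boundary line. Two of these markers form a decreasing pair exactly when they belong to the same strip or to different constraints. In other words, they form the skew sum, over $u$, of direct sums of copies of $21$.
\item[--] The markers of the horizontal strips, in the north-west quadrant, defined symmetrically. Two of them form a decreasing pair exactly when they belong to the same strip or to different unknowns.
\end{itemize}

Let $P$ be the set given by the same construction, with the same scopes, when $\Sigma$ and all the $R_u$ are singletons. It has at most $5m+1$ points. Its markers form two decreasing sequences, of lengths $2|U|$ and $2|V|$.

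\begin{Lemma}\label{lem:anchor}
The system has a solution if and only if $T$ has an occurrence of $P$ that maps the origin to the origin.
\end{Lemma}

\begin{proof}
A solution selects one strip for each constraint and one for each unknown. The origin, the markers of these strips and the links of the selected vertical strips form an occurrence of $P$.

Conversely, an occurrence that fixes the origin preserves the quadrants. A decreasing sequence in the south-east quadrant of $T$ uses at most two markers of each constraint, and uses two only if they bound the same strip. Hence the two markers of $u$ in $P$ are mapped to those of some strip $(u,t^u)$. Likewise, the markers of $v$ are mapped to those of some strip $(v,a_v)$. For $v\in V_u$, the corresponding link of $P$ is then mapped to a link lying in both strips. This means that $t^u_v=a_v$, so $(a_v)$ is a solution.
\end{proof}

\subsection{Grids in the text}

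\begin{Lemma}\label{lem:nogrid}
Let $L=15\ell+5\lceil\sqrt m\,\rceil$. The set $T$ contains no $2L$-grid.
\end{Lemma}

\begin{proof}
Cut the plane into vertical bands: one for the markers of each unknown, one for the origin, and one for the strips of each constraint. Cut it symmetrically into horizontal bands. Each band has at most $5$ occupied cells, and at most $1+m+3|U|\le5m$ cells are occupied.

We first check that no cell contains a $3\ell$-grid. A cell of markers has no decreasing sequence of length $3$, hence no $3$-grid. Suppose that the cell of the links of $u$ and $v$ has a $3\ell$-grid, with value intervals $J_1<\cdots<J_{3\ell}$. A strip meeting both $J_i$ and $J_{i+3}$ would contain $J_{i+1}$ and $J_{i+2}$, and thus a decreasing pair of links, which is excluded. So $J_1,J_4,\ldots,J_{3\ell-2}$ meet disjoint sets of strips. This gives an $\ell$-grid in the word $(t_v)_{t\in R_u}$, a contradiction.

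Now suppose that $T$ has a $2L$-grid. Call one of its intervals \emph{narrow} if it lies within a band, and \emph{wide} otherwise. A band meets at most two wide intervals. On each axis, keep $L$ intervals of the same kind.
\begin{itemize}
\item[--] If both families are wide, each cell meets at most four of the $L^2$ rectangles. Thus $L^2\le20m$.
\item[--] If just one family is narrow, the points in one of its intervals lie in at most $5$ perpendicular bands. These bands must meet all $L$ wide intervals, so $L\le10$.
\item[--] If both are narrow, the same remark shows that each family lies in at most $5$ bands. Some cell then contains a $\lceil L/5\rceil$-grid, so $L<15\ell$.
\end{itemize}
Each conclusion contradicts the choice of $L$.
\end{proof}

\subsection{Forcing the origin}
A \emph{block} of a permutation is a set of points with consecutive positions and consecutive values. For $g\ge2$, the only block of $\gamma_g$ with more than one point is $\gamma_g$ itself. Indeed, by~\eqref{eq:gamma}, values in adjacent positions differ by at least $g$. So such a block has values in every residue class modulo $g$, and hence contains a point with $i=0$ and a point with $i=g-1$. It then contains the positions $g$ and $g(g-1)+1$, whose values are $g^2$ and $1$.

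Take $g=2L$. Let $\pi$ and $\tau$ be the permutations obtained from $P$ and $T$ by replacing the origin with a tiny copy of $\gamma_g$.

\begin{Proposition}\label{prop:red}
The system has a solution if and only if $\tau$ contains $\pi$. The length of $\pi$ is $\Theta(m+s^2)$, and both permutations can be constructed in time $m^{O(1)}2^{O(s)}$.
\end{Proposition}

\begin{proof}
The statements on length and time follow from the construction and Theorem~\ref{thm:list}. By Lemma~\ref{lem:anchor}, a solution gives an occurrence of $\pi$.

Conversely, take an occurrence of $\pi$ in $\tau$. Among the points of the copy of $\gamma_g$ in $\pi$, consider those that are mapped into the copy of $\gamma_g$ in $\tau$. They form a block of $\gamma_g$. If there were at most one of them, then $T$ would contain $\gamma_g$, against Lemma~\ref{lem:nogrid}. So the first copy is mapped onto the second. Shrinking both to the origin, we can apply Lemma~\ref{lem:anchor}.
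\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Lemma~\ref{lem:sat} and Proposition~\ref{prop:red} turn a formula with $N$ clauses into a pair $(\pi,\tau)$ with
$$
k=\Theta(s^2),\qquad \log n=O(s),\qquad s^3=\Theta(N\log N).
$$
The construction takes time $2^{O(s)}=2^{o(N)}$. Both $k^{3/2}/\log k$ and $(k/\log k)\log n$ are $O(N)$. An algorithm running in time $2^{o(k^{3/2}/\log k)}n^{o(k/\log k)}$ would thus decide the formula in time $2^{o(N)}$.
\end{proof}

\section{Finding a pattern in a dense matrix}\label{sec:upper}

It remains to prove Theorem~\ref{thm:fh}. Since $c(\pi)$ is always finite, we may assume that $k$ is large. The following result allows us to work with matrices that have very few zeros.

\begin{Theorem}[{Cibulka and Kyn\v cl~\cite[Thm.~1.5]{ck}}]\label{thm:ck}
If $1/N<\theta<1$ and $\ex(N,\pi)<\theta N^2$, then
$$
c(\pi)\le2N^{3+\lceil-\log N/\log\theta\rceil}.
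$$
\end{Theorem}

We shall distribute the points of $\pi$ among about $\sqrt k$ bands in each direction, so that in every band the expected number of points falling on a zero is small. The difficulty is that the zeros may be concentrated exactly where $\pi$ has many points. We therefore create the bands in several rounds, and cut the pattern in each round according to the zeros that it sees.

\subsection{Boards}
Fix $\pi\in\Sn_k$ and a binary matrix $M$.

\begin{Definition}
A \emph{board} is a minor of $M$, cut into $a$ vertical and $a$ horizontal bands of $2^R$ lines each, together with two non-decreasing maps. The first sends the positions of $\pi$ to the vertical bands, the second sends its values to the horizontal bands.

For a cell $(u,v)$, let $k_{uv}$ be the number of points of $\pi$ sent to it, and let $z_{uv}$ be its proportion of zeros. Its \emph{weight} is
$$
\omega_{uv}=\frac1a+\frac ak\,k_{uv}.
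$$
Given an array $y=(y_{uv})$, the \emph{$y$-load} of a band is the sum of $\omega_{uv}y_{uv}$ over its cells. The board has \emph{type} $(a,R,\eps)$ if every $z$-load is at most $\eps$.
\end{Definition}

If $y\ge0$ and a band has $y$-load at most $\eps$, then, summing over this band,
\begin{equation}\label{eq:loads}
\sum y_{uv}\le\eps a\qquad\hbox{and}\qquad\sum k_{uv}\,y_{uv}\le\eps k/a .
\end{equation}
Note also that merging the lines of a band in groups of equal size does not increase any $z_{uv}$.

\begin{Lemma}\label{lem:finish}
If there is a board of type $(a,R,\eps)$ with $2^R\ge2k$ and $0<64\eps k/a<1$, then $M$ contains $\pi$.
\end{Lemma}

\begin{proof}
Give each band an independent uniform shift $\xi\in\{0,\ldots,2^{R-1}-1\}$. If the point $(i,\pi(i))$ is sent to the cell $(u,v)$, put it in column $\xi_u+i$ and row $\xi_v+\pi(i)$ of this cell. This preserves both orders, and the point falls on a zero with probability at most $4z_{uv}$. By~\eqref{eq:loads}, the expected number of such points in a band is at most $4\eps k/a$. Lemma~\ref{lem:round} gives shifts for which this number is less than $1$ in every band.
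\end{proof}

\subsection{Splitting the bands}
Write $\kappa=\lceil\ln k\rceil$.

\begin{Lemma}\label{lem:split}
Let $b\ge2$ be a power of two. Assume that $R$ is even, $b^3\kappa\le R/2$, $a^2b\le k$ and $\eps\ge1/k$. If there is a board of type $(a,R,\eps)$, then there is one of type $(ab,R/2,336\eps)$.
\end{Lemma}

\begin{proof}
Let $K=b^2\kappa$, so that $b^K\le2^{R/2}$. For $0\le i\le K$, cut each band into $b^i$ equal intervals, said to be of \emph{level} $i$. Independently, each band chooses a uniform level in $\{0,\ldots,K-1\}$, then a uniform interval of that level.

Fix a cell, with proportion of zeros $z$. The two chosen intervals define a rectangle, with proportion of zeros $y$. The intervals of the next levels cut it into $b^2$ rectangles. Let $x_1,\ldots,x_{b^2}$ be their proportions of zeros, and let $z^*=\max_t x_t$. We claim that
\begin{equation}\label{eq:smooth}
\E\,z^*\le6z+2/k^2 .
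\end{equation}

Let $\phi(x)=x\ln x$, with $\phi(0)=0$, and put $\delta=b^{-2}\sum_t\phi(x_t)-\phi(y)$. If $y>0$, then
$$
b^2\delta=\sum_t\big(x_t\ln(x_t/y)-x_t+y\big).
$$
Each term is non-negative. It is also at least $x_t-2y$, because $x\ln(x/y)\ge2x-ey$. Therefore $z^*\le2y+b^2\delta$, which holds for $y=0$ as well.

Let $H(i,j)$ be the mean of $\phi(y)$ when the chosen levels are $i$ and $j$, and extend this definition to $i,j\le K$. By convexity, $\phi(z)\le H(i,j)\le0$. The following sum telescopes along $2K-1$ diagonals:
$$
\E\,\delta=\frac1{K^2}\sum_{0\le i,j<K}\big(H(i+1,j+1)-H(i,j)\big)\le\frac{2\,|\phi(z)|}K .
$$
Since $\E\,y=z$ and $|\phi(z)|\le2z\ln k+1/k^2$, this proves~\eqref{eq:smooth}.

The weights in a band add up to at most $1+a\le k/2$. Hence each $z^*$-load has expectation at most $6\eps+1/k\le7\eps$. By Lemma~\ref{lem:round}, we can choose the intervals so that all $z^*$-loads are at most $\eps'=112\eps$.

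Keep only the chosen intervals, and cut each of them into $b$ equal new bands. Each new band has at least $2^{R/2}$ lines, and we merge them down to exactly $2^{R/2}$. A new cell inside the old cell $(u,v)$ has proportion of zeros at most $z^*_{uv}$.

Give each point of $\pi$ a mass, equal to the value $z^*_{uv}$ of its old cell. By~\eqref{eq:loads}, a point has mass at most $\eps'a$, and an old band has total mass at most $\eps'k/a$. We can thus cut the points of each old band, taken in order, into $b$ consecutive groups (possibly empty) of mass at most $\eps'k/(ab)+\eps'a$. Send these groups to the $b$ new bands. The load of a new band is then at most
$$
\frac1{ab}\cdot b\,\eps'a+\frac{ab}k\Big(\frac{\eps'k}{ab}+\eps'a\Big)\le3\eps'. \qedhere
$$
\end{proof}

\subsection{Discarding zeros}
A band with $2^R$ lines offers $R$ dyadic scales. Keeping only a few of them makes most zeros disappear, and we gain in both directions.

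\begin{Lemma}\label{lem:clean}
Let $R=4KR'$, where $K$ and $R'$ are positive integers, and assume that $0<\eps a\le2^{-12}$. If there is a board of type $(a,R,\eps)$, then there is one of type $(a,R',2^{12}\eps/K^2)$.
\end{Lemma}

\begin{proof}
The two maps, and hence the weights, will not change. Put $w=R'+1$, so that $Kw\le R-1$. For $0\le j\le K$, cut each horizontal band into $2^{jw}$ equal intervals of level $j$. Independently, each horizontal band chooses a uniform level $j<K$ and a uniform interval of that level. Keep this interval only, and merge its rows into $2^w$ equal groups.

In the resulting cell $(u,v)$, call a column \emph{blank} if it has only zeros. Let $d_{uv}$ be the proportion of blank columns. Let $f_{uv}$ be the proportion of entries that are zero and lie outside the blank columns. Let $\zeta_j$ be the probability that a uniform column of the original cell vanishes on a uniform interval of level $j$. Then $\zeta_0\le\cdots\le\zeta_K\le z_{uv}$, and
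$$
\E\,d_{uv}=\frac1K\sum_{j<K}\zeta_j\le z_{uv},\qquad
\E\,f_{uv}=\frac1K\sum_{j<K}(\zeta_{j+1}-\zeta_j)\le\frac{z_{uv}}K .
$$
By Lemma~\ref{lem:round}, with constant variables on the vertical bands, we can choose the intervals so that all $(d+Kf)$-loads are at most $32\eps$.

By~\eqref{eq:loads}, the proportion of columns of a vertical band that are blank in some cell is at most $32\eps a\le1/2$. Delete exactly half of the columns of each vertical band, including these. The proportion of zeros in a cell is now at most $2f_{uv}$, so all loads are at most $64\eps/K$.

The cells have $2^{R-1}$ columns and $2^w$ rows. We repeat the operation with rows and columns exchanged. This is possible since $Kw\le R-1$ and $32\,(64\eps/K)\,a\le1/2$. We obtain cells with $2^w$ columns and $2^{w-1}$ rows, and loads at most $2^{12}\eps/K^2$. It remains to merge the columns in pairs.
\end{proof}

\subsection{Iteration}

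\begin{proof}[Proof of Theorem~\ref{thm:fh}]
Let $R_0$ be the largest power of two such that $A:=R_0^3\le\sqrt k$. Then $A>\sqrt k/8$. Put
$$
q_0=k^{-1/2}(\log k)^{-690},\qquad \eta=q_0R_0^2/2,\qquad N=2^{R_0}.
$$
Let $M$ be an $N\times N$ matrix whose proportion of zeros is at most $\eta$. We show that $M$ contains $\pi$.

We consider boards of type
\begin{equation}\label{eq:type}
(A/R^3,\ R,\ qR^2),\qquad\hbox{with } R=2^\rho .
\end{equation}
The matrix $M$ itself, seen as a single cell of weight $2$, is such a board, with $R=R_0$ and $q=q_0$. As long as $R\ge16\kappa^2$, we shall replace
$$
\rho\ \hbox{ by }\ \rho-\lfloor\rho/18\rfloor,\qquad\hbox{and}\qquad q\ \hbox{ by }\ 2^{27}q .
$$
As $k$ is large, we have $\rho\ge54$ in each round, and $\rho$ is multiplied by at most $35/36<2^{-1/25}$. So there are at most $25\log\log k$ rounds, and throughout,
\begin{equation}\label{eq:q}
1/k\le q_0\le q\le q_0(\log k)^{675}=k^{-1/2}(\log k)^{-15}.
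\end{equation}

Let us justify one round. Write $j=\lfloor\rho/18\rfloor\ge3$, $R'=R/2^j$, $b=8^j$ and $a=A/R^3$. Then $b^3\le\sqrt R$ and $\kappa\le\sqrt R/4$. Moreover $ab=A/R'^3\le\sqrt k$. Lemma~\ref{lem:split} thus gives a board of type $(A/R'^3,\,R/2,\,336qR^2)$. By~\eqref{eq:q},
$$
336\,qR^2\cdot ab=336\,qA\,b/R\le336\,q\sqrt k\le2^{-12}.
$$
So Lemma~\ref{lem:clean} applies, with $K=R/(8R')$. The new loads are at most $2^{12}\cdot336\cdot64\,qR'^2\le2^{27}qR'^2$, as announced.

At least one round takes place, since $R_0>k^{1/6}/2$. When the process stops, we have a board of type~\eqref{eq:type} with
$$
(16\kappa^2)^{17/18}\le R<16\kappa^2 .
$$
The lower bound gives $2^R\ge2k$. The upper bound and~\eqref{eq:q} give
$$
64\cdot qR^2\cdot\frac{kR^3}A\le512\,q\sqrt k\,R^5=O\big((\log k)^{-5}\big)<1 .
$$
By Lemma~\ref{lem:finish}, $M$ contains $\pi$.

We have proved that $\ex(N,\pi)<(1-\eta)N^2$. Here $\eta\le k^{-1/6}$ and $-\log(1-\eta)\ge\eta$. Theorem~\ref{thm:ck} now yields
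$$
\log c(\pi)\le1+4R_0+\frac{R_0^2}\eta=1+4R_0+\frac2{q_0}=O\big(\sqrt k\,(\log k)^{690}\big). \qedhere
$$
\end{proof}

Together with Proposition~\ref{prop:algo}, this completes the proof of Theorem~\ref{thm:main}.

\section{Final comments}

The two bounds of Theorem~\ref{thm:main} still differ by a power of $\log k$ in the exponent. In the lower bound, one logarithm is lost in the routing, as it is in~\cite{marx}. In the upper bound, each of the $O(\log\log k)$ rounds of Section~\ref{sec:upper} loses a constant factor. We have not tried to reduce the number $690$, and we do not know whether $\log c(\pi)=O(\sqrt k)$ for all patterns. Some complexity hypothesis is needed for the lower bound, since the problem lies in NP.

\medskip
Our two combinatorial theorems show each other to be nearly optimal. Let $L(\pi)$ be the exponential growth rate of the number of $\pi$-avoiding permutations. There are at most $L(\pi)^n$ of these in $\Sn_n$~\cite{arratia}, and $L(\pi)\le2.88\,c(\pi)^2$~\cite{cibulka}. If every permutation of $\Sn_n$ is a product of two of them, then $L(\pi)^{2n}\ge n!$, so that $L(\pi)\ge\sqrt{n/e}$. Hence Corollary~\ref{cor:prod} gives $c(\gamma_\ell)=2^{\Omega(\ell)}$. This is Fox's lower bound in the form quoted in~\cite{ck}, and it shows that $\sqrt k$ cannot be lowered in Theorem~\ref{thm:fh}. Conversely, Theorem~\ref{thm:fh} shows that the pattern length $O(\log^2n)$ in Corollary~\ref{cor:prod} is optimal up to a power of $\log\log n$. For a monotone pattern, whose growth rate is $(k-1)^2$, the same argument requires a length of order at least $n^{1/4}$.

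\medskip
Finally, our hard patterns are built for the purpose. It would be interesting to know whether a uniformly random pattern is as hard to detect, and which patterns admit, like the monotone ones, a test in time $k^{O(1)}n$.

\end{document}
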